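\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\newtheorem{theo}{Theorem}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\WW}{{\mathbb{W}}}
\newcommand{\Aff}{{\mathbb{A}}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\calO}{{\mathcal{O}}}
\newcommand{\mm}{{\mathfrak{m}}}
\newcommand{\MM}{{\mathfrak{M}}}
\newcommand{\NN}{{\mathfrak{N}}}
\newcommand{\pp}{{\mathfrak{p}}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[Nash problem over a discrete valuation ring]{Nash problem for surfaces over a discrete valuation ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
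We determine the Nash families of integral points of any quasi-projective surface over a complete discrete valuation ring, of equal or mixed characteristic, whose residue field is algebraically closed of characteristic other than $2$, $3$ and $5$. The description fails for these three primes. For surfaces with a simultaneous minimal resolution the Nash mapping is bijective in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Nash~\cite{Na} observed that the arcs through the singular locus of a variety of characteristic $0$ fall into finitely many irreducible families. Each family singles out a divisor over the variety, and he asked which divisors occur.

For surfaces the question was answered by Fern\'andez de Bobadilla and Pe Pereira~\cite{FP}: over an algebraically closed field of characteristic $0$, the families correspond bijectively to the components of the exceptional set of the minimal resolution. In higher dimension there are essential divisors which come from no family (\cite{IK}, \cite{dF}, \cite{JK}). De Fernex and Docampo~\cite{dFD} proved, in characteristic $0$, that the exceptional divisors of a minimal model always occur, although in general they are not the only ones. In positive characteristic de Fernex and Wang~\cite{dFW} settled the rational double points.

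An arc in a $k$-variety $X_0$ is a section of the constant family $X_0\otimes k[[t]]$. The question therefore makes sense for the sections of an arbitrary degeneration of surfaces, and for the $p$-adic solutions of a system of equations. This is the form in which we study it.

Let $R$ be a complete discrete valuation ring with uniformizer $\pi$, fraction field $F$ and algebraically closed residue field $k$ of characteristic $p\geq 0$. The main examples are $k[[\pi]]$ and the ring of Witt vectors $\WW(k)$. A \emph{variety over} $R$ is an integral, separated, flat $R$-scheme $X$ of finite type. It is a \emph{surface over} $R$ if it has relative dimension two, so that as a scheme it is a threefold. The set $X(R)$ is the set of $k$-points of the Greenberg scheme $\Gr(X)$ (see~\cite{Gr}), whose points we call \emph{arcs}.

Given a closed subscheme $Z$ of the special fibre $X_k$, let $\Gr(X)_Z$ be the space of arcs centred in $Z$. A \emph{Nash family} is an irreducible component of $\Gr(X)_Z$ whose generic arc has dense image in $X$. For a surface, the Nash families cover all the arcs of $\Gr(X)_Z$ which are not contained in the singular locus of $X$. The generic arc of a Nash family defines a prime divisor $E$ over $X$ of \emph{multiplicity one}, that is, with $\ord_E\pi=1$. This assignment is the \emph{Nash mapping}. It is injective, and the problem is to find its image, the set of \emph{Nash divisors} of $(X,Z)$.

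Write $X_Z=\Spec_X\calO_X[\pi^{-1}\mathcal{I}_Z]$ for the dilatation of $Z$; it equals $X$ if $Z=X_k$. A \emph{minimal model} over a variety is a projective birational morphism to it from a variety $Y$ with terminal singularities and relatively nef canonical class. We denote the discrepancy of $E$ by $a(E,Y)$. A \emph{simultaneous minimal resolution} of a surface is a projective birational morphism $f:Y\to X$, with $Y$ smooth over $R$, which contracts neither a component nor a $(-1)$-curve of $Y_k$.

\medskip
\noindent\textbf{Main Theorem.}
{\em Let $X$ be a surface over $R$ and let $Z\subset X_k$ be a closed subscheme.
\begin{enumerate}[\rm(1)]
\item Assume $p\neq 2,3,5$, and let $Y$ be a minimal model over $X_Z$ (one exists if $X$ is quasi-projective). The Nash mapping is a bijection onto the set of divisors $E$ of multiplicity one, centred in $Z$, such that $a(E,Y)<1$.
\item Assume that $\dim Z\leq 1$ and that $X$ has a simultaneous minimal resolution $f:Y\to X$. Then, for any $p$, taking centres on $Y$ gives a bijection between the Nash families and the irreducible components of $f^{-1}(Z)$.
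\end{enumerate}
Statement {\rm(1)} is false for $R=k[[\pi]]$ when $p$ is $2$, $3$ or $5$, and it is false over any $R$ in every relative dimension greater than two.}
\medskip

The theorem of~\cite{FP} is the case of (2) in which $p=0$, the family is constant and $Z$ is the singular locus. As an arithmetic example, the surface $x^2+y^3+z^5=0$ over $\WW(k)$ is resolved simultaneously by blowing up singular sections. Hence for every prime $p$ its solutions divisible by $p$ form exactly eight Nash families.

The main result is (1), in which nothing is assumed about the singularities of $X$ or of its fibres. At this level of generality the answer is given neither by the divisors lying on the minimal model (see paragraph~\ref{veronese}) nor by the essential divisors. For instance, by~\cite{JK} the complex threefold $xy=z^2-\pi^5$ has two essential divisors over the origin, both of multiplicity one, and only one family. For $p=2,3,5$ we prove that the condition in (1) is still sufficient, but we have no full description.

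The proof has two halves. The first one (Theorem~\ref{monotone}) says that the order of a pluricanonical form increases strictly along any adjacency between families of arcs. It is valid in all dimensions. As in~\cite{Le}, \cite{Re} and~\cite{FP}, an adjacency is realized by a wedge, and as in~\cite{Pe} and~\cite{FP} we keep track of the returns of the generic arc. The use of the canonical class of a minimal model comes from~\cite{dFD}, and orders of pluricanonical forms are essentially the weights of~\cite{MN}. In mixed characteristic a wedge is defined over the Witt vectors of a valuation ring, so that we can neither differentiate it nor take Euler characteristics. We count parameters instead. We cut out the returns with the factorization theorem of Fargues and Fontaine~\cite{FF}, much as Drinfeld~\cite{Dr} uses Weierstrass division. Then we show that the jets of the wedge at the returns are defined over a small valued field, and apply Abhyankar's inequality.

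The second half shows that a divisor of discrepancy at least one is not a Nash divisor. We lift its arcs to a twisted form of the canonical cover of $Y$. This is a complete intersection, so we can count the equations of its jet schemes, in the spirit of~\cite{Mu} and~\cite{MR}. The numerical input is a weak version of the description of terminal threefold points by Reid and Mori (\cite{Rei}, \cite{Mo}; see~\cite{Ji} for related work in characteristic $p>5$). We prove what is needed directly, allowing $p$ to divide the index. The restriction on $p$ enters through the results of~\cite{B+} and~\cite{BK}. The examples for $p\leq 5$ in the last section are variants of those of Totaro~\cite{To}.

\section{Preliminaries}

\subsection{}\label{greenberg}
A general reference for Greenberg schemes is~\cite{CNS}. Only their topology matters here, so we work with perfect $k$-algebras; if $p=0$, ``perfect'' means reduced. For such an algebra $A$ put $R(A)=A[[\pi]]$ if $R=k[[\pi]]$, and $R(A)=R\otimes_{\WW(k)}\WW(A)$ in mixed characteristic. Each element of $R(A)$ has a unique expansion $\sum[a_i]\pi^i$, where $[a]$ is the multiplicative representative of $a\in A$.

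If $X$ is of finite type over $R$, the functor $A\mapsto X(R(A)/\pi^n)$ is represented by the perfection $\Gr_n(X)$ of a $k$-scheme of finite type, and $\Gr(X)=\varprojlim\Gr_n(X)$. We write $\gamma_n$ for the image in $\Gr_n(X)$ of an arc $\gamma$. The scheme $\Gr_n(\Aff^N)$ is a perfect affine space of dimension $Nn$, and each equation over $R$ imposes $n$ equations on it. If $X$ is affine, then so is $\Gr(X)$, and its $A$-points are $X(R(A))$.

An arc $\gamma$ with residue field $\kappa$ is a morphism $\Spec R(\kappa)\to X$, and it defines an order function $\ord_\gamma$. For a regular function $h$, the condition $\ord_\gamma h\geq e$ is given by finitely many equations. In particular every generization of a dominant arc is dominant. A birational morphism of varieties is injective on dominant arcs, and it is bijective on them if it is proper.

Since $R(A)$ has no $\pi$-torsion, the dilatation induces a homeomorphism
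\begin{equation}\label{dilatation}
\Gr(X_Z)\cong\Gr(X)_Z.
\end{equation}

\subsection{}\label{charts}
Let $E$ be a divisor of multiplicity one over a variety $X$. As $k$ is perfect, a normal model containing $E$ is smooth over $R$ at the generic point of $E$. Hence $E$ has a \emph{chart}: a smooth affine variety $W$ whose special fibre is a dense open subset of $E$, with a morphism $W\to X$ which is an open immersion on generic fibres. After shrinking $W$, any finitely many given non-zero rational functions become units times powers of $\pi$.

The space $\Gr(W)$ is irreducible. Let $\gamma_E\in\Gr(X)$ be the image of its generic point, and let $N_E$ be the closure of $\gamma_E$. The arc $\gamma_E$ is dominant and $\ord_{\gamma_E}=\ord_E$.

Suppose now that $W\to X$ is a \emph{resolution}, that is, a proper birational morphism from a regular variety. At the centre of an arc of $W$ the function $\pi$ is not in the square of the maximal ideal, so $W$ is smooth over $R$ there. Consequently any arc of $X$ which lifts to $W$ belongs to $N_E$ for some component $E$ of $W_k$ of multiplicity one. Thus $\Gr(X)$ has finitely many Nash families, and each of them is $N_E$ for a unique $E$.

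\subsection{}\label{quoted}
A variety with a divisor of multiplicity one is generically smooth over $R$, and we consider only generically smooth varieties. If $X$ is normal of relative dimension $d$, we denote by $\omega_X=\calO_X(K_X)$ its relative dualizing sheaf, which is $\Omega^d_{X/R}$ on the smooth locus. It defines the order $\ord_E\omega$ of a rational $m$-canonical form $\omega$ along a prime divisor $E$. If $\omega$ generates $\calO_Y(mK_Y)$ at the centre of $E$, then $\ord_E\omega=m\,a(E,Y)$.

We use the following results about a surface $X$ over $R$.
\begin{enumerate}[(a)]
\item It has a resolution which is an isomorphism over the regular locus~\cite{CP}.
\item If $X$ is quasi-projective and $p\neq 2,3,5$, there is a minimal model over $X$. It is obtained by running the relative minimal model program \cite[Theorem~G]{B+} on a projective resolution (\cite{CP}, \cite{KW}) of a projective closure of $X$.
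\item If $X$ is terminal, it is regular outside finitely many closed points of $X_k$ \cite[Theorem~2.29]{Ko}. If moreover $p\neq 2,3,5$, all the sheaves $\calO_X(iK_X)$, $i\in\ZZ$, are Cohen--Macaulay. This is \cite[Theorem~3 and Section~3]{BK}, together with~\cite{Mur} when $p=0$.
\end{enumerate}

\subsection{}
The next lemma is a form of the change of variables lemma of~\cite{DL}.

\begin{lema}\label{hensel}
Let $W$ be smooth of relative dimension $d$ over $R$, let $q:W\to\Aff^d$ be a morphism, and let $n>2e$. On the locus of $\Gr_n(W)$ where the Jacobian of $q$ has order $e$, the non-empty closed fibres of the mapping to $\Gr_n(\Aff^d)$ have dimension $e$.
\end{lema}
\begin{proof}
Fix $y\in R^d$. By Hensel's lemma, any point of the fibre over $y$ modulo $\pi^n$ is congruent modulo $\pi^{n-e}$ to a solution $x\in W(R)$ of $q(x)=y$ at which the Jacobian has order $e$. There are finitely many such $x$, because they are isolated in the fibre of $q_F$. In \'etale coordinates,
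$$q(x+\pi^{n-e}v)\equiv y+\pi^{n-e}Dq(x)v\pmod{\pi^n}.$$
By the Smith normal form, the kernel of $Dq(x)$ on $(R/\pi^e)^d$ has dimension $e$.
\end{proof}

For $\beta\in\Gr(\Aff^d)$, the codimension of the closure of $\beta_n$ in $\Gr_n(\Aff^d)$ does not decrease with $n$. Let $\cd(\beta)$ be its limit. If $\cd(\beta)$ is finite and $\beta'\neq\beta$ is a generization of $\beta$, then $\cd(\beta')<\cd(\beta)$.

Given a generically \'etale morphism $q:X\to\Aff^d$, write $dq=dq_1\wedge\dots\wedge dq_d$. Applying Lemma~\ref{hensel} to a chart of a divisor $E$ of multiplicity one, we get
\begin{equation}\label{change}
\cd(q\gamma_E)=\ord_E(dq).
\end{equation}

\section{Wedges and their fields of definition}

\subsection{}
Let $C$ be an algebraically closed extension of $k$, complete for a non-trivial absolute value which is trivial on $k$. Let $V$ be its valuation ring and $\kappa$ its residue field. A \emph{wedge} in an affine variety $X$ is a point $\varphi\in X(R(V))$. Its \emph{special arc} and its \emph{generic arc} are its images in $X(R(\kappa))$ and in $X(R(C))$.

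An element of $R(V)$ is \emph{primitive of degree} $n$ if its image in $R(\kappa)$ has order $n<\infty$. For $z\in V$ with $|z|<1$ put $\xi_z=\pi-[z]$.

\begin{lema}[\cite{FF}]\label{disc}
A primitive element of degree $n$ is the product of a unit and $n$ elements of the form $\xi_z$. The quotient $\calO_z=R(V)/\xi_z$ is the valuation ring of a complete algebraically closed field $C_z$. The mapping $a\mapsto[a]$ from $V$ to $\calO_z$ is surjective and preserves absolute values.
\end{lema}
\begin{proof}
In equal characteristic this is Weierstrass preparation. For $R=\WW(k)$ and $\pi=p$ it is proved in \cite[\S\S2.2 and 2.4]{FF}. We deduce the general case from this one. The assertions about $\xi_0=\pi$ are clear.

Let $g$ be primitive of positive degree and not divisible by $\pi$. Its norm to $\WW(V)$ is primitive of positive degree and not divisible by $p$. So the norm vanishes in a quotient $\calO$ of $\WW(V)$ of the kind described in the statement, of characteristic $0$. The image of the norm in $\calO$ is the product of the images of $g$ under the homomorphisms $R(V)\to\calO$ given by the $\WW(k)$-embeddings of $R$ in $\calO$. One of them, say $\vartheta$, kills $g$.

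Choose $z$ with $\vartheta([z])=\vartheta(\pi)$. Then $\vartheta$ induces a bijection from $R(V)/(\xi_z,[z])=V/z$ to $\calO/\vartheta([z])$. Hence $\ker\vartheta=(\xi_z)+[z]\ker\vartheta$, and $\ker\vartheta=(\xi_z)$ by completeness. So $\xi_z$ divides $g$, and the factorization follows by induction on the degree. Taking $g$ of degree one gives the remaining assertions.
\end{proof}

We call the ideals $(\xi_z)$ the \emph{points of the disc}, and label each of them by one choice of $z$. Fix $\varpi\in V$ with $0<|\varpi|<1$. By the lemma, $\xi_z$ generates a maximal ideal of the domain $R(V)[1/[\varpi]]$. The completion $B_z$ at this ideal is a discrete valuation ring with uniformizer $\xi_z$ and residue field $C_z$. Its elements can be written as $\sum[a_i]\xi_z^i$ with $a_i\in C$. We have $B_0=R(C)$, and $B_z$ is an $F$-algebra for $z\neq 0$.

Suppose that the special arc $\gamma$ of a wedge is dominant. Then every non-zero function on $X$ pulls back to a primitive element. So each point of the disc defines a valuation $\ord_z$ on the function field of $X$, and by Lemma~\ref{disc} any non-zero rational function $h$ satisfies
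\begin{equation}\label{degree}
\ord_\gamma h=\sum_z\ord_z h.
\end{equation}
The sum is finite, and $\ord_0$ is the order along the generic arc.

\subsection{}
By a \emph{subfield} of $C$ we mean a closed, algebraically closed subfield $C'$ containing $k$. To \emph{adjoin} an element to $C'$ is to pass to the smallest subfield containing both. By Abhyankar's inequality, this increases by at most one the sum of the rational rank of the value group and the transcendence degree of the residue field $\kappa'$. Hence, if $C'$ is obtained from $k$ by adjoining $M$ elements and its absolute value is non-trivial, then
\begin{equation}\label{abhyankar}
\operatorname{trdeg}_k\kappa'\leq M-1.
\end{equation}
If $C'$ is non-trivially valued and contains $z$, we mark with a prime the objects $V'$, $\calO'_z$, $C'_z$, $B'_z$ attached to it. They are contained in the corresponding objects for $C$.

\begin{lema}\label{descent}
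Let $\Sigma$ be a finite set of points of the disc with labels in $C'$, and let $x\in R(V)$. If the image of $x$ in $B_z/\xi_z^n$ lies in $B'_z/\xi_z^n$ for every $z\in\Sigma$, then its image in $R(\kappa)/\pi^{n|\Sigma|}$ lies in $R(\kappa')/\pi^{n|\Sigma|}$.
\end{lema}
\begin{proof}
Take $\varpi\in C'$. Put $g=\prod_{z\in\Sigma}\xi_z^n$, $L=R(V)/g$ and $L'=R(V')/g$. Filtering by the partial products of $g$, we see that $L'\subset L$ and that $L/L'$ is a successive extension of the modules $\calO_z/\calO'_z$. So $L/L'$ has no $[\varpi]$-torsion.

By the Chinese remainder theorem $L[1/[\varpi]]=\prod_{z\in\Sigma}B_z/\xi_z^n$, and similarly for $L'$. Therefore the class of $x$ lies in $L'$. Finally, the reduction $R(V)\to R(\kappa)$ sends $g$ to $\pi^{n|\Sigma|}$.
\end{proof}

\section{Codimension estimates}

\subsection{The local estimate}
An arbitrary point of $(B_z/\xi_z^n)^d$ is defined after adjoining $dn$ elements. Fewer are needed for the image of a point at which $q$ ramifies.

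\begin{lema}\label{local}
Let $W$ be a smooth $F$-variety of dimension $d$ and let $q:W\to\Aff^d_F$ be a morphism. Let $z\neq 0$, and let $\varphi\in W(B_z)$ be a point at which the Jacobian of $q$ has order $e$, with $0<2e<n$. Let $C'$ be a subfield containing $z$. After adjoining at most $dn-e-1$ elements to $C'$, the coordinates of $q(\varphi)$ modulo $\xi_z^n$ lie in $B'_z/\xi_z^n$.
\end{lema}
\begin{proof}
The centre of $\varphi$ is a $C_z$-point of the zero set of the Jacobian, which has dimension at most $d-1$ over $F$. The field $C'_z$ is algebraically closed and contains $F$. So after adjoining $d-1$ elements the centre is a $C'_z$-point.

Take \'etale coordinates near the centre, defined over $F$. After adjoining $d(n-e-1)$ further elements, there is a point $\psi\in W(B'_z)$ such that, in these coordinates, $\varphi=\psi+\xi_z^{n-e}v$ with $v\in B_z^d$. The Jacobian has order $e$ at $\psi$, and
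$$q(\varphi)\equiv q(\psi)+\xi_z^{n-e}Dq(\psi)v\pmod{\xi_z^n}.$$
In suitable bases over $B'_z$, the matrix $Dq(\psi)$ is diagonal with entries $\xi_z^{e_i}$, where $\sum e_i=e$. The right hand side then depends on the $i$-th coordinate of $v$ only modulo $\xi_z^{e-e_i}$. This requires $de-e$ more elements. The total is
$$(d-1)+d(n-e-1)+(de-e)=dn-e-1.$$
\end{proof}

\subsection{The estimate along a wedge}\label{setting}
Let $X$ be an affine variety of relative dimension $d\geq 1$ with a resolution $W\to X$. Let $\omega$ be a non-zero rational $m$-canonical form, $m\geq 1$, which is regular on the smooth locus of $W_F$. Choose a generically \'etale morphism $q:X\to\Aff^d$, and consider the rational function $h=(dq)^m/\omega$. For a dominant arc $\gamma$ with $\cd(q\gamma)<\infty$ put
$$\wt(\gamma)=\cd(q\gamma)-\frac1m\ord_\gamma h.$$
By~(\ref{change}) we have $\wt(\gamma_E)=\frac1m\ord_E\omega$.

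\begin{prop}\label{wedge}
Let $\varphi$ be a wedge with special arc $\gamma$ and generic arc $\gamma'$. Assume that $\gamma$ is dominant and that $\cd(q\gamma)<\infty$. Then $\wt(\gamma)\geq\wt(\gamma')$. If $q\gamma\neq q\gamma'$, then $\wt(\gamma)\geq\wt(\gamma')+1$.
\end{prop}
\begin{proof}
Call a point $z\neq 0$ of the disc a \emph{return} if $\ord_zh>0$. If there are no returns, then $\ord_\gamma h\leq\ord_{\gamma'}h$ by~(\ref{degree}). Both claims follow, because $q\gamma'$ is a generization of $q\gamma$. So let $z_1,\dots,z_s$ be the returns, with $s\geq 1$.

For a return $z$, the dominant morphism $\Spec B_z\to X$ lifts to $W_F$. We claim that its centre $x$ is a smooth point of $W_F$. This is clear if $F$ has characteristic $0$. Otherwise $F^{1/p}=F(\pi^{1/p})$ and $B_z=C[[\pi-z]]$. In this ring $\pi$ is not a $p$-th power modulo the square of the maximal ideal, so the same is true in the regular ring $\calO_{W,x}$. Hence $\calO_{W,x}\otimes_FF^{1/p}$ is regular, which proves the claim.

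Let $e_i$ be the order of the Jacobian of $q:W_F\to\Aff^d_F$ along the lifting at $z_i$. Since $\omega$ is regular at the centre, $0<\ord_{z_i}h\leq me_i<\infty$. By~(\ref{degree}),
\begin{equation}\label{orders}
\ord_\gamma h\leq\ord_{\gamma'}h+m\sum_i e_i.
\end{equation}

Take $n$ larger than all the $2e_i$, and so large that the closure of $(q\gamma')_n$ has codimension $\cd(q\gamma')$. We build a subfield $C'$ starting from $k$. First adjoin $z_1,\dots,z_s$. Next, for each $i$, adjoin the $dn-e_i-1$ elements given by Lemma~\ref{local}. Finally adjoin a transcendence basis of the field generated by the coordinates of $(q\gamma')_n$, which has $dn-\cd(q\gamma')$ elements. Setting $N=n(s+1)$, we have adjoined at most
$$M=dN-\cd(q\gamma')-\sum_i e_i$$
elements.

Lemma~\ref{descent} applies to the coordinates of $q(\varphi)$, with $\Sigma=\{0,z_1,\dots,z_s\}$. It shows that $(q\gamma)_N$ is defined over $\kappa'$. The absolute value of $C'$ is non-trivial, because $z_1\in C'$. By~(\ref{abhyankar}), the closure of $(q\gamma)_N$ has dimension at most $M-1$. Therefore
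$$\cd(q\gamma)\geq\cd(q\gamma')+\sum_i e_i+1.$$
Together with~(\ref{orders}) this gives $\wt(\gamma)\geq\wt(\gamma')+1$.
\end{proof}

\subsection{Arbitrary adjacencies}

\begin{theo}\label{monotone}
Let $X$ and $\omega$ be as in paragraph~\ref{setting}. If $E$ and $E'$ are distinct divisors of multiplicity one over $X$ and $N_E\subset N_{E'}$, then
$$\ord_E\omega\geq\ord_{E'}\omega+m.$$
\end{theo}
\begin{proof}
Choose a regular function $x$ with $\ord_Ex\neq\ord_{E'}x$, and regular functions $y_1,\dots,y_d$ with independent differentials. The morphism $q=(x+\pi^ly_1,y_2,\dots,y_d)$ is generically \'etale for all $l$ but at most one. For large $l$ its first coordinate has different orders along $E$ and $E'$. So we may assume $q\gamma_E\neq q\gamma_{E'}$. Write $h=h_1/h_2$ with $h_1$ and $h_2$ regular.

There are a valuation ring $V$, of arbitrary rank and with algebraically closed fraction field, and a morphism $\Spec V\to\Gr(X)$ sending the generic point to $\gamma_{E'}$ and the closed point to $\gamma_E$. Let $\gamma_\pp$ be the image of a prime $\pp$. It is a dominant arc. The integers $\cd(q\gamma_\pp)$ and $\ord_{\gamma_\pp}h_i$ do not decrease with $\pp$, and they are bounded by their values at $\gamma_E$. Hence the triple
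$$(q\gamma_\pp,\ \ord_{\gamma_\pp}h_1,\ \ord_{\gamma_\pp}h_2),$$
which determines $\wt(\gamma_\pp)$, runs through a finite sequence of values.

The finitely many arcs $q\gamma_\pp$ are distinguished at some finite level. So the primes at which the triple has reached or passed a given value are defined by finitely many equations, and hence by a single element $b\in V$. If the value is not the first one, then $\pp=\bigcap_l(b^l)$ and $\pp'=\sqrt{(b)}$ are consecutive primes, and the triple changes to this value between them.

The completion of the rank one valuation ring $V_{\pp'}/\pp V_{\pp'}$ gives a wedge with generic arc $\gamma_\pp$ and special arc $\gamma_{\pp'}$. By Proposition~\ref{wedge} the weight does not decrease at any of these steps. It grows by at least one at a step where $q\gamma_\pp$ changes, and there is such a step. Thus $\wt(\gamma_E)\geq\wt(\gamma_{E'})+1$.
\end{proof}

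\begin{cor}\label{discrepancy}
Let $f:Y\to X$ be a projective birational morphism of varieties over $R$. Assume that $Y$ is terminal and has a resolution, and that $K_Y$ has non-negative degree on the curves of $Y_k$ contracted by $f$. If $E\neq E'$ and $N_E\subset N_{E'}$ in $\Gr(X)$, then
$$a(E,Y)\geq a(E',Y)+1.$$
\end{cor}
\begin{proof}
We may replace $X$ by any affine neighbourhood of the centre of $\gamma_E$. As $f$ is birational, there is an effective Cartier divisor $D$ on $Y$ such that $-D$ is $f$-ample. Let $mK_Y$ be Cartier, with $m>0$. Then $mK_Y-D$ is ample on the fibres over $X_k$, so it is ample after shrinking $X$ further.

Hence for some $l>0$ there is a section $\omega$ of $lmK_Y$ whose divisor equals $lD$ near the centre of $\gamma_E$ on $Y$. Since $Y$ is terminal, $\omega$ is regular on a resolution. Theorem~\ref{monotone} gives
$$a(E,Y)+\frac1m\ord_ED=\frac{\ord_E\omega}{lm}\geq\frac{\ord_{E'}\omega}{lm}+1\geq a(E',Y)+1.$$
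Now let $m$ tend to infinity.
\end{proof}

\subsection{Complete intersections}
We also need an estimate in the opposite direction. Let $U$ be defined by polynomials $g_1,\dots,g_c$ in a principal open subset of $\Aff^{d+c}_R$. It need not be flat over $R$. Let
$$\Omega_U=\frac{dx_1\wedge\dots\wedge dx_{d+c}}{dg_1\wedge\dots\wedge dg_c}$$
be the residue form, defined where $U_F$ is smooth of dimension $d$.

\begin{prop}\label{lci}
Let $W$ be a smooth variety of relative dimension $d$ with irreducible special fibre $G$, and let $W\to U$ be an open immersion on generic fibres. If the image $\gamma$ of the generic point of $\Gr(W)$ is the generic point of a component of $\Gr(U)$, then $\ord_G\Omega_U\leq 0$.
\end{prop}
\begin{proof}
Number the variables so that the Jacobian $\Delta$ of $g_1,\dots,g_c$ with respect to the last $c$ of them is non-zero on $W$. Let $q$ be the projection to the first $d$ variables, and put $b=\ord_G(dq)$ and $e=\ord_G\Delta$. Since $\Omega_U=\pm dq/\Delta$, we have to prove that $b\leq e$.

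By~(\ref{change}), there is an $l$ such that the closure $\Gamma$ of $(q\gamma)_l$ has codimension $b$. The conditions $(q\beta)_l\in\Gamma$ and $\ord_\beta\Delta\geq e$ on an arc $\beta$ are given by finitely many functions on $\Gr(U)$ which vanish at $\gamma$. The local ring of the reduced scheme $\Gr(U)$ at $\gamma$ is a field. So these functions are annihilated by a function $\sigma$ with $\sigma(\gamma)\neq 0$. We may take $\sigma$ divisible by the coefficient of $\pi^e$ in $\Delta$. All these relations hold already on $\Gr_n(U)$, for some $n>\max(l,2e)$.

The non-empty open subset $\{\sigma\neq 0\}$ of $\Gr_n(U)$ is mapped by $q$ into a set of dimension $dn-b$. Its closed fibres have dimension at most $e$, by Lemma~\ref{hensel} applied to $g(y,\cdot):\Aff^c\to\Aff^c$ for $y\in R^d$. On the other hand it is defined by $cn$ equations in $(d+c)n$ variables, so its dimension is at least $dn$. Thus $dn\leq dn-b+e$.
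\end{proof}

\section{Bijectivity for surfaces with a simultaneous resolution}

We prove part (2) of the Main Theorem. Let $T_1,\dots,T_s$ be the irreducible components of $f^{-1}(Z)$. They are curves or isolated points. Let $E_i$ be the divisor obtained by blowing up $Y$ at the generic point of $T_i$. It has multiplicity one, and $a(E_i,Y)$ is $1$ if $T_i$ is a curve and $2$ if it is a point.

By~(\ref{dilatation}), the generic point of the irreducible space $\Gr(Y)_{T_i}$ is $\gamma_{E_i}$. Every dominant arc of $\Gr(X)_Z$ lifts to $Y$, so it belongs to some $N_{E_i}$. It remains to exclude an inclusion $N_{E_i}\subset N_{E_j}$ with $i\neq j$.

A curve of $Y_k$ contracted by $f$ has negative self-intersection and is not a $(-1)$-curve. By adjunction $K_Y$ has non-negative degree on it. Hence Corollary~\ref{discrepancy} excludes the inclusion unless $T_i$ is an isolated point of $f^{-1}(Z)$.

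In that case, replace $X$ by an affine neighbourhood of $f(T_i)$. The point $T_i$ is a whole fibre of the Stein factorization $Y\to\Spec\calO(Y)$. So there is a function $g\in\calO(Y)$ which vanishes on $T_j$ and not at $T_i$. Let $\omega$ be a non-zero section of $\omega_Y$. As $l$ grows, the order of $g^l\omega$ along $E_i$ is constant, while its order along $E_j$ tends to infinity. By Theorem~\ref{monotone} the inclusion is impossible. \qed

\section{The general case}

\subsection{}
We prove part (1). By~(\ref{dilatation}) we may replace $X$ by $X_Z$ and consider the whole space $\Gr(X)$.

If $E$ has multiplicity one and is not a Nash divisor, then $N_E\subset N_{E'}$ for a Nash divisor $E'\neq E$, by paragraph~\ref{charts}. Since $a(E',Y)\geq 0$, Corollary~\ref{discrepancy} gives $a(E,Y)\geq 1$. This implication holds for every $p$.

Conversely, let $E$ be a Nash divisor. Since $Y\to X$ is injective on dominant arcs, $\gamma_E$ is also the generic point of a component of $\Gr(Y)$. If its centre is a regular point of $Y$, then $Y$ is smooth there. In that case $E$ is a component of $Y_k$ and $a(E,Y)=0$.

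So we assume that the centre is a singular point $P$, which is a closed point of $Y_k$. Let $r$ be the Cartier index of $K_Y$ at $P$. We shrink $Y$ so that it is affine, $P$ is its only singular point, and $\calO_Y(rK_Y)$ has a generator $\theta$. We have to prove that $a(E,Y)<1$.

\subsection{The canonical cover}
Let $K$ be the function field of $Y$. Choose a non-zero rational canonical form $\eta$ and write $\theta=h\eta^r$. On $K(T_1,\dots,T_l)$ consider the $r$-canonical form
$$\Theta=h\Bigl(\eta\wedge\frac{dT_1}{T_1}\wedge\dots\wedge\frac{dT_l}{T_l}\Bigr)^r.$$
It does not depend on $\eta$, and it does not change if the $T_i$ are multiplied by non-zero elements of $K$.

\begin{lema}\label{positive}
Let $G$ be a prime divisor on a normal variety with function field $K(T_1,\dots,T_l)$. If the centre of $G$ on $Y$ is $P$, then $\ord_G\Theta>0$.
\end{lema}
\begin{proof}
The residue field of the restriction of $\ord_G$ to $K$ has transcendence degree at least two over $k$. By Zariski's criterion, the restriction is $\nu\ord_{E_0}$ for a divisor $E_0$ over $P$ and an integer $\nu\geq 1$.

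Choose $\eta$ generating the dualizing sheaf at $E_0$, and let $t$ be a uniformizer of $\calO_{E_0}$. On the regular scheme $\Spec\calO_{E_0}\times(\PP^1)^l$, the divisor of the form $t^{-1}\eta\wedge\bigwedge_i dT_i/T_i$ is minus a reduced divisor with simple normal crossings. Such a pair is log canonical, so this form has order at least $-1$ along $G$. Hence
$$\ord_G\Theta\geq\nu\,r\,a(E_0,Y)+r(\nu-1)>0.$$
\end{proof}

Since $p$ may divide $r$, we use the $\Gm$-cover of $Y$ instead of the cyclic one. Put
$$S=\bigoplus_{i\in\ZZ}H^0(Y,\calO_Y(iK_Y))\subset K[T^{\pm1}],\qquad Y'=\Spec S,$$
where $T$ stands for $\eta$. The generator $\theta$ gives a unit $w=hT^r$ of degree $r$. The variety $Y'$ is normal, and it is a $\Gm$-torsor over $Y\setminus\{P\}$.

By the minimality of $r$, the ideal $\MM$ generated by $\mm_P$ and by the $S_i$ with $r\nmid i$ satisfies $S/\MM=k[w^{\pm1}]$. It has height three, and it defines the preimage of $P$. The form $\Omega=T^{-1}\eta\wedge dT/T$ does not depend on $\eta$. It generates $\omega_{Y'}$ over $Y\setminus\{P\}$, and hence everywhere. We have $\Omega^r=w^{-1}\Theta$.

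\begin{lema}\label{hypersurface}
The local ring $A=S_\MM$ has embedding dimension at most four. In particular it is a complete intersection.
\end{lema}
\begin{proof}
By paragraph~\ref{quoted}(c), a system of parameters of $\calO_{Y,P}$ is a regular sequence on $A$. So $A$ is Cohen--Macaulay, and it is Gorenstein because $\Omega$ generates its dualizing module. Its punctured spectrum is regular, and by Lemma~\ref{positive} all divisors over its closed point have positive discrepancy. Hence $A$ is pseudo-rational \cite[\S4]{LT}.

Let $J$ be a parameter ideal which is a reduction of the maximal ideal $\mm$. In a pseudo-rational ring of dimension three, the integral closure of $J^3$ is contained in $J$ \cite[\S2]{LT}. So $\mm^3\subset J$. If $\mm^2\subset J$, then $\mm/J$ lies in the one-dimensional socle of $A/J$, and the lemma follows.

Suppose that $\mm^2\not\subset J$. Then $\mm^2$ spans the socle of $A/J$. So the embedding dimension of $A$ is $e+1=e+\dim A-2$, where $e$ is the multiplicity. By Sally's theorem~\cite{Sa}, a Gorenstein local ring with this embedding dimension has Gorenstein associated graded ring. The Artinian reduction of this graded ring has its socle in degree two, so its $a$-invariant is $-1$. Thus the exceptional divisor $D$ of the blow-up $B$ of $\mm$ satisfies $\omega_D\cong\calO_D(-1)=\calO_D(D)$.

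The extended Rees algebra of $\mm$ is Gorenstein too, so $\omega_B\cong\calO_B(lD)$ for some integer $l$. Adjunction gives $l=0$, and therefore $\Omega$ generates $\omega_B$. The exceptional divisors of the normalization of $B$ then have discrepancy at most $0$, which is a contradiction.
\end{proof}

Write $S$ as a graded quotient of $Q=R[w^{\pm1},x_1,\dots,x_n]$, where $x_i$ has degree $\delta_i$ and maps to a non-zero element of $\MM$. The preimage of $\MM$ is $\NN=(\pi,x_1,\dots,x_n)$. By Lemma~\ref{hypersurface}, the kernel is generated at $\NN$ by $c=n-2$ homogeneous elements $f_1,\dots,f_c$. Let $\epsilon_1,\dots,\epsilon_c$ be their degrees.

The kernel modulo $(f_1,\dots,f_c)$ is annihilated by a homogeneous element $\rho\notin\NN$. Multiplying by a power of $w$, we may assume that $\rho$ has degree $0$. After shrinking $Y$, the variety $Y'$ is defined by $f_1,\dots,f_c$ in $\Spec Q[1/\rho]$. The residue form
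$$\Omega_f=\frac{w^{-1}dw\wedge dx_1\wedge\dots\wedge dx_n}{df_1\wedge\dots\wedge df_c}$$
generates $\omega_{Y'}$, and it is homogeneous of degree $\delta=\sum\delta_i-\sum\epsilon_j$. Since $\Theta$ generates $\omega_{Y'}^r$ and has degree $0$, we obtain
\begin{equation}\label{residue}
\Omega_f^r=(\text{unit of }\calO(Y))\cdot w^{\delta}\,\Theta.
\end{equation}

\subsection{Twisted equations}\label{twist}
For $\alpha\in\frac1r\ZZ$ put
$$m_i=\lfloor\delta_i\alpha\rfloor+1,\qquad n_j=\lfloor\epsilon_j\alpha\rfloor+1,\qquad s(\alpha)=\sum_i m_i-\sum_j n_j-\delta\alpha.$$
Consider the regular ring $Q^\sharp=R[u,y,\bar w^{\pm1},\bar x_1,\dots,\bar x_n]/(\pi-uy)$. The substitution
\begin{equation}\label{substitution}
w=u^{r\alpha}\bar w,\qquad x_i=u^{m_i}\bar x_i
\end{equation}
identifies $Q[u^{\pm1}]$ with $Q^\sharp[1/u]$.

We have $m_i>\delta_i\alpha$ and $\pi=uy$. So a homogeneous element of $\NN$ of degree $\epsilon$ lies in $u^{\lfloor\epsilon\alpha\rfloor+1}Q^\sharp$. In particular $f_j=u^{n_j}g_j$ with $g_j\in Q^\sharp$. Moreover the elements of $Q$ of degree $0$ lie in $Q^\sharp$, and those of them which belong to $\NN$ are divisible by $u$.

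\begin{lema}\label{lower}
For every $\alpha\in\frac1r\ZZ$ we have $s(\alpha)>0$.
\end{lema}
\begin{proof}
Let $H$ be the closure of $\Spec S[u^{\pm1}]$ in $\Spec Q^\sharp[1/\rho]$. It has codimension $c$, the $g_j$ vanish on it, and it maps to $Y$.

We first check that $u$ is not a unit on $H$. For $N\gg 0$ define a valuation $v$ on $S[u^{\pm1}]$ by
$$v(xu^l)=N\ord_E(x^r/w^i)+i\alpha+l\qquad(x\in S_i),$$
and on sums of such terms by taking the minimum. Then $v(u)=1$ and $v(\bar w)=v(\rho)=0$. Since $E$ is centred at $P$, the values $v(y)$ and $v(\bar x_i)$ are positive. So $v$ has a centre on $H$, at which $u$ vanishes.

Let $G$ be a component of $\{u=0\}$ in the normalization of $H$. Its centre on $Y$ is $P$. Consider the rational form on $H$ given by
$$\Omega_g=\frac{u^{-1}du\wedge\bar w^{-1}d\bar w\wedge d\bar x_1\wedge\dots\wedge d\bar x_n}{dg_1\wedge\dots\wedge dg_c}.$$
Its numerator generates the dualizing sheaf $\omega^\sharp$ of $\Spec Q^\sharp[1/\rho]$. The morphism from the Koszul complex of $g_1,\dots,g_c$ to $\calO_H$ induces a homomorphism
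$$\omega_H=\mathcal{E}xt^c(\calO_H,\omega^\sharp)\longrightarrow\omega^\sharp/(g_1,\dots,g_c)\omega^\sharp\longrightarrow\omega^\sharp\otimes\calO_H,$$
which is the adjunction isomorphism where $u\neq 0$. Hence $\omega_H\subset\calO_H\Omega_g$. The dualizing sheaf of the normalization is contained in $\omega_H$, so $\ord_G\Omega_g\leq 0$.

By~(\ref{substitution}) we have $u^{-1}du\wedge\Omega_f=\pm u^{\sum m_i-\sum n_j}\Omega_g$. Let $\Theta$ now be the form of Lemma~\ref{positive} in the two variables $T$ and $u$. Using~(\ref{residue}) and $\ord_Gw=r\alpha\ord_Gu$, we find
$$0<\frac1r\ord_G\Theta=s(\alpha)\ord_Gu+\ord_G\Omega_g\leq s(\alpha)\ord_Gu.$$
\end{proof}

As in the classical theory of terminal points~\cite{Rei}, we now compare $\alpha$ with $-\alpha$.

\begin{lema}\label{upper}
If $\alpha\in\frac1r\ZZ$ is not an integer, then $s(\alpha)<1$.
\end{lema}
\begin{proof}
Let $n'$ be the number of indices $i$ with $\delta_i\alpha\in\ZZ$, and let $c'$ be the number of indices $j$ with $\epsilon_j\alpha\in\ZZ$. Then
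$$s(\alpha)+s(-\alpha)=(n+n')-(c+c')=2+n'-c'.$$
Let $L\subset\Spec Q[1/\rho]$ be the subscheme where all the $x_i$ with $\delta_i\alpha\notin\ZZ$ vanish. Every homogeneous element whose degree $\epsilon$ satisfies $\epsilon\alpha\notin\ZZ$ vanishes on $L$. Hence $L\cap Y'$ is defined in $L$ by $c'$ equations, and $S_1$ vanishes on it.

The elements of $S_1$ have no common zero over $Y\setminus\{P\}$. So $L\cap Y'$ is the zero set of $\NN$, which has codimension $n'+1$ in $L$. By Krull's theorem $c'\geq n'+1$. Thus $s(\alpha)+s(-\alpha)\leq 1$, and $s(-\alpha)>0$ by Lemma~\ref{lower}.
\end{proof}

\subsection{End of the proof}
Put $a=a(E,Y)$ and $\alpha=a-\lfloor a\rfloor\in\frac1r\ZZ$. If $\alpha\neq 0$, take $m_i$, $n_j$ and $s=s(\alpha)$ as in paragraph~\ref{twist}. If $\alpha=0$, take instead $m_i=n_j=s=0$. In both cases $s=\sum m_i-\sum n_j-\delta\alpha$, and $s<1$ by Lemma~\ref{upper}. We prove that $a\leq s$.

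Perform the substitution~(\ref{substitution}) with $u=\pi$ and $y=1$. The equations $\pi^{-n_j}f_j$ have coefficients in $R$, and they define a closed subscheme
$$U\subset\Spec R[\bar w^{\pm1},\bar x_1,\dots,\bar x_n][1/\rho].$$
It maps to $Y$, and $U_F=Y'_F$. Up to a unit, its residue form is $\Omega_U=\pi^{-\sum m_i+\sum n_j}\Omega_f$.

Let $W\to Y$ be a small chart of $E$. Take for $\eta$ a generator of $\omega_W$, so that $h$ is a unit times $\pi^{ra}$. Consider $W\times\Gm$ with coordinate $\tau=\pi^{\lfloor a\rfloor}T$, and let $G$ be its special fibre. Its generic fibre is the preimage of $W_F$ in $Y'_F$.

The function $\bar w=\pi^{-r\alpha}hT^r$ is a unit of $W$ times $\tau^r$. Since $x_i^r/w^{\delta_i}\in\mm_P$, the integer $\ord_Gx_i$ is larger than $\delta_i\alpha$, so it is at least $m_i$. Hence the $\bar x_i$ are regular on $W\times\Gm$. We obtain a morphism $W\times\Gm\to U$ over $Y$, which is an open immersion on generic fibres.

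Let $\gamma\in\Gr(U)$ be the image of the generic point of $\Gr(W\times\Gm)$. We claim that $\gamma$ is the generic point of a component. Let $\beta$ be a generization of $\gamma$. Its image in $\Gr(Y)$ is a generization of $\gamma_E$, so it equals $\gamma_E$. After extending the residue field, this image is an arc of $W$. Since $\bar w$ is a unit along $\beta$, so is $\tau$. Thus $\beta$ comes from an arc of $W\times\Gm$, and it is a specialization of $\gamma$. Hence $\beta=\gamma$, as claimed.

We have $\ord_G\Theta=ra$ and $\ord_Gw=r\alpha$. Proposition~\ref{lci} and formula~(\ref{residue}) now give
$$0\geq\ord_G\Omega_U=a+\delta\alpha-\sum_i m_i+\sum_j n_j=a-s.$$
Therefore $a(E,Y)\leq s<1$, and part (1) is proved. \qed

\section{The excluded cases}

In both examples $X$ is terminal and $Z=X_k$, so that $X$ is its own minimal model.

\subsection{Higher dimension}\label{veronese}
Let $d\geq 2$. Give each variable of $R[x_0,\dots,x_d]/(x_0^2-\pi)$ odd degree, and let $X$ be the spectrum of the even part. It is a toric singularity of type $\frac12(1,\dots,1)$. Blowing up the vertex gives a resolution with one exceptional divisor $E$, of discrepancy $(d-1)/2$. So $X$ is terminal.

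The divisor $E$ has multiplicity one, and the other component of the special fibre has multiplicity two. By paragraph~\ref{charts}, $E$ is the only Nash divisor. For $d=2$ this is a Nash divisor which does not lie on the minimal model. For $d\geq 3$ it has $a(E,X)\geq 1$, so statement (1) fails.

\subsection{Characteristics $2$, $3$ and $5$}

\begin{prop}\label{example}
Let $p$ be $2$, $3$ or $5$, and let $R=k[[\pi]]$. There is a terminal affine surface $X$ over $R$ such that $K_X$ is Cartier, $X_k$ is $p$ times a prime divisor, $X_F$ is smooth and $X(R)\neq\emptyset$.
\end{prop}

Such an $X$ contradicts statement (1). Indeed, a section lifts to a resolution, so there is a Nash divisor. But every divisor of multiplicity one is exceptional over $X$, so its discrepancy is a positive integer.

\begin{proof}
By Artin~\cite{Ar} there is a smooth affine surface $M$ over $k$ with an action of $\ZZ/p$, free outside one fixed point, whose quotient $\bar M$ has a rational double point. It is of type $D_4$, $E_6$ or $E_8$ respectively. We may assume that $\omega_{\bar M}$ has a generator $\theta$. It also generates $\omega_M$.

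Let $\Gamma$ be the normalization of the line $\Spec k[\pi]$ in the extension $y^p-y=\pi^{1-p}$. This $\ZZ/p$-cover is ramified only at $\pi=0$, where its different has exponent $p(p-1)$. So $\pi^{1-p}d\pi$ generates $\omega_\Gamma$.

In the manner of~\cite{To}, consider the diagonal quotient $\mathcal{X}=(M\times\Gamma)/(\ZZ/p)$, and put $X=\mathcal{X}\otimes_{k[\pi]}R$. The action is free outside one point, whose image we call $P$. Hence $X_F$ is smooth, $X_k$ is $p$ times a prime divisor, and
$$\Omega=\theta\wedge\pi^{1-p}d\pi$$
generates $\omega_{\mathcal{X}}$. The fixed point of $M$ gives a section. It remains to prove that $\Omega$ has positive order along every divisor over $P$.

For a divisorial valuation $v$ on a function field over $k$, measure differential forms against the $\calO_v$-lattice generated by the products of forms $dg/g$. Call the resulting order $\lambda_v$. It is superadditive on exterior products, and $\lambda_v(dg)\geq v(g)$. On forms of top degree it is the usual order plus one.

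Let $v$ be the valuation of a divisor over $P$. Put $n=v(\pi)>0$ and $N=(p-1)n$. The restriction of $v$ to $k(\bar M)$ is $\nu v_0$, with $v_0$ the valuation of a divisor and $\nu\geq 1$. On forms coming from $\bar M$ we have $\lambda_v\geq\nu\lambda_{v_0}$. Since $\bar M$ has canonical singularities, $\lambda_{v_0}(\theta)\geq 1$.

Write $k(M)=k(\bar M)(z)$ with $z^p-z=f$, so that a generator of the group adds $1$ to both $y$ and $z$. Choose $z$ so that the order $b\geq 0$ of the pole of $f$ at $v_0$ is minimal. If $b>0$, then either $p\nmid b$ or the leading coefficient of $f$ is not a $p$-th power. In both cases $\lambda_{v_0}(df)=-b$.

The invariant function $g=y-z$ satisfies $g^p-g=\pi^{1-p}-f$. Therefore
$$v(g)\geq-\frac{\max(N,\nu b)}{p},\qquad df=dg+\pi^{-p}d\pi,\qquad\Omega=-\pi\,\theta\wedge dg,$$
where the last equality uses $\theta\wedge df=0$.

If $\nu b\leq N$, then $\lambda_v(\Omega)\geq n+\nu-N/p$. If $\nu b>N$, write $\theta=df\wedge\beta$, where $\beta$ is a rational $1$-form on $\bar M$ with $\lambda_{v_0}(\beta)\geq 1+b$. Then $\Omega=-\pi\cdot\pi^{-p}d\pi\wedge\beta\wedge dg$, and
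$$\lambda_v(\Omega)\geq n-N+\nu(1+b)-\frac{\nu b}{p}>n+\nu-\frac Np.$$
In both cases $\lambda_v(\Omega)\geq\nu+n/p>1$. So $\Omega$ has positive order along the divisor, and $X$ is terminal.
\end{proof}

This completes the proof of the Main Theorem.

\end{document}
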